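# Soergel's categorification theorem with independent parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Soergel categorified the one-parameter Hecke algebra of a Coxeter group. Antor and Elias recently showed that two generators joined by a finite bond can be given independent parameters if the bond is $2p^j$ and the ground field has characteristic $p$. We remove this restriction for large classes of Coxeter groups, using comodules over a nil-Hecke algebra whose coproduct is twisted by a bicharacter. We obtain the categorification theorem, the classification of indecomposables and the Hom formula for the generic Hecke algebra of every even Coxeter group, in every characteristic. The same holds for every irreducible finite or affine Coxeter group except $F_4$ and $\tilde F_4$. In characteristic 2 it holds for every finite Coxeter group.

## 1. Known and new results

Let $(W,S)$ be a Coxeter system with $S$ finite. Partition $S$ into *blocks* so that conjugate generators lie in the same block. Let $\Gamma$ be the free abelian group on the blocks, and let $d_s\in\Gamma$ be the block of $s$.

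The Hecke algebra $H$ over $\mathbb Z[\Gamma]=\bigoplus_\gamma\mathbb Zq^\gamma$ has generators $T_s$, subject to the braid relations and
$$(T_s+1)(T_s-q^{d_s})=0 .$$
For the finest partition, $H$ is the *generic* Hecke algebra. Every Hecke algebra of $W$ with unequal parameters is a specialization of it.

Write $d(w)$ for the sum of the $d_s$ along a reduced word for $w$, and $\operatorname{tr}$ for the coefficient of $T_e$. The rules $q^\gamma\mapsto q^{-\gamma}$ and $T_s\mapsto T_s^{-1}$ define both the bar automorphism and an anti-automorphism $\omega$.

### Previous results

Soergel [So] treats one block and a reflection faithful representation. He proves that his bimodules categorify $H$, that the indecomposables are indexed by $W$ up to shift and are self-dual, and that Hom spaces are free of an explicit rank. Elias–Williamson [EW] and Abe [Ab] allow more general representations, still with one parameter.

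For unequal parameters, folding handles the quasi-split values, through Grothendieck groups that record traces of an automorphism [Lu, Ch. 16], [El]. Some affine algebras have realizations in equivariant K-theory [Ka].

The strongest extension of Soergel's theorem that I know is due to Antor and Elias [AE, §1]. They categorify $H$ over $k$ under the following condition:

> If $s,t$ lie in different blocks, then $m_{st}\in\{2,\infty\}$, or $\operatorname{char}k=p>0$ and $m_{st}=2p^j$.

They also show that this condition is necessary for such a grading on the diagrammatic Hecke category. Their theorem covers finite and affine Weyl groups in special characteristic. It does not cover the generic algebra of $I_2(12)$ over any field, or that of $B_2$ in characteristic zero.

### The new theorem

Let $k$ be algebraically closed, and let $\Phi_n$ be the $n$-th cyclotomic polynomial.

**Definition.** A *twist* consists of scalars $\kappa_s\in k^\times$ for $s\in S$ and a subset $S_0\subset S$, such that:

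* if the block of $s$ has more than one element, then $\kappa_s=1$ and $s\notin S_0$;
* if $s\in S_0$, then $\kappa_s=-1$;
* if $s,t$ lie in different blocks and $2<m_{st}<\infty$, then $s,t\in S_0$ or $\Phi_{m_{st}/2}(\kappa_s\kappa_t)=0$.

**Theorem A.** *Every twist gives a commutative $\Gamma$-graded $k$-algebra $R$ and a $k$-linear Krull–Schmidt monoidal category $\mathcal S$, with shifts $\langle\gamma\rangle$ and generators $B_s$, having the following properties.*

1. *The split Grothendieck ring admits a $\mathbb Z[\Gamma]$-algebra isomorphism $\operatorname{ch}:K_0(\mathcal S)\to H$ with $\operatorname{ch}B_s=1+T_s$.*
2. *The indecomposables are pairwise non-isomorphic objects $B_w\langle\gamma\rangle$, for $w\in W$ and $\gamma\in\Gamma$, and*
$$\operatorname{ch}B_w\in T_w+\sum_{y<w}\mathbb N[\Gamma]\,T_y .$$
3. *The $R$-module $\operatorname{Hom}^\bullet(M,N)=\bigoplus_\gamma\operatorname{Hom}(M\langle\gamma\rangle,N)$ is free of graded rank $\operatorname{tr}\big(\operatorname{ch}N\cdot\omega(\operatorname{ch}M)\big)$.*
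4. *Suppose that $k=\mathbb C$ and all $|\kappa_s|=1$, or that $S_0=\emptyset$ and all $\kappa_s=\pm1$. Then $B_w$ is self-dual up to shift, and $\overline{\operatorname{ch}B_w}=q^{-d(w)}\operatorname{ch}B_w$.*

For $n>1$, we have $\Phi_n(1)=0$ in $k$ exactly when $n$ is a power of the characteristic. So the hypothesis of Antor and Elias is precisely the case $\kappa=1$, $S_0=\emptyset$.

**Corollary B.** *Statements 1–3 hold for the generic Hecke algebra in the following cases.*

* *(a) $W$ is even, meaning that every $m_{st}$ with $s\ne t$ is even or infinite. The characteristic is arbitrary.*
* *(b) Each edge of the Coxeter graph with finite even label has an endpoint on no other edge with finite label. The characteristic is arbitrary.*
* *(c) $W$ is any finite Coxeter group, and $\operatorname{char}k=2$.*

*In each case the elements $\operatorname{ch}B_w$ form a basis with structure constants in $\mathbb N[\Gamma]$. In cases (a) and (b), statement 4 holds over $\mathbb C$.*

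*Proof.* For (a), take $S_0=S$. For (b), take $S_0=\emptyset$. For each edge with label $2n$, choose one endpoint $t$ as in the hypothesis and let $\kappa_t$ be a root of $\Phi_n$. Set all other $\kappa_s=1$. For (c), use $\kappa=1$ on components of type $F_4$ and (b) on the others. ∎

Case (b) contains all triangle groups $(2,m,m')$ and all irreducible finite and affine groups except $F_4$ and $\tilde F_4$. For generic parameters the comparison is as follows.

| $W$ | Antor–Elias | This paper |
|---|---|---|
| $I_2(2n)$, $n\ge2$ | $n=p^j$, characteristic $p$ | all $n$, all characteristics |
| even groups | finite labels $2p^j$ for a single $p$ | all labels, all characteristics |
| $B_n,\tilde B_n,\tilde C_n$ | characteristic 2 | all characteristics |
| $\tilde G_2$ | characteristic 3 | all characteristics |
| $F_4,\tilde F_4$ | characteristic 2 | characteristic 2 |

**Scope.** Twists do not always exist: the generic algebra of the triangle group $(3,4,6)$ has none. The category $\mathcal S$ is an ordinary monoidal category, but maps of nonzero degree satisfy the interchange law only up to a bicharacter. This is how it escapes the obstruction in [AE]. For the same reason, one-variable Hecke algebras are in general obtained by specializing $K_0(\mathcal S)$ and not by collapsing the grading.

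**Method and credit.** We define *nil-Hecke data* (§2), construct one from each twist (§3), and prove statements 1–3 for every datum (§§4–5). Duality is proved in §6. Section 7 recovers Soergel's bimodules as a special case.

The untwisted coproduct is due to Kostant and Kumar [KK]. Its dual algebra is related to Soergel's category in [Fi] and [Pa]. Section 4 adapts the formalism of bialgebroid comodules [Sch]. Section 5 adapts Libedinsky's light leaves [Li] and the argument modulo lower terms of [EW].

## 2. Nil-Hecke data

In §§2, 4 and 5, $k$ may be any field, $\Gamma$ any abelian group, and $d_s\in\Gamma$ any elements that agree on conjugate generators. The algebra $H$ is defined as before.

Modules are $\Gamma$-graded, and elements in formulas are homogeneous. The shift $\langle\gamma\rangle$ raises degrees by $\gamma$. The graded rank of a free module is $\sum q^{|b|}$, summed over a homogeneous basis. The symbol $\doteq$ means equality up to a factor in $k^\times$.

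Fix a symmetric bicharacter $\chi:\Gamma\times\Gamma\to k^\times$, and write $\chi(a,b)=\chi(|a|,|b|)$. Let $R$ be a commutative graded $k$-algebra with finitely many generators, whose degrees are all positive under some homomorphism $\Gamma\to\mathbb Z$. Then finitely generated graded projective $R$-modules are free. Assume
$$\chi(r,r')\,rr'=rr'\qquad(r,r'\in R).\tag{2.1}$$

For left $R$-modules $E,F$, put
$$E\boxtimes F=(E\otimes_kF)\big/\big(re\otimes f-\chi(r,e)\,e\otimes rf\big).$$
By (2.1), the rule $er=\chi(r,e)^{-1}re$ makes $E$ a bimodule, and $\boxtimes$ is the resulting tensor product over $R$. So $\boxtimes$ is associative with unit $R$.

Let $A\supset R$ be a graded algebra. Give $A\otimes_kA$ the product
$$(a\otimes b)(a'\otimes b')=\chi(b,a')\,aa'\otimes bb'.$$
Then $A\boxtimes A=(A\otimes_kA)/J$, where $J$ is the right ideal generated by the elements $r\otimes1-1\otimes r$. It suffices to let $r$ run over algebra generators of $R$.

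**Definition.** A *nil-Hecke datum* is such an algebra $A$, with elements $x_s\in A$ of degree $d_s$ and $\alpha_s\in R$ of degree $-d_s$, satisfying the axioms below. We put $\kappa_s=\chi(d_s,d_s)$ and $g_s=1-\alpha_sx_s$.

* **(N1)** $x_s^2=0$, $\;x_s\alpha_s+\alpha_sx_s=1+\kappa_s$, and $x_sR\subset R+Rx_s$.
* **(N2)** The $x_s$ satisfy the braid relations up to factors in $k^\times$. The products $x_w$ along chosen reduced words form a left $R$-basis of $A$.
* **(N3)** Left multiplication by $r\otimes1$ and by $X_s=x_s\otimes1+g_s\otimes x_s$ descends to $A\boxtimes A$ and makes it a left $A$-module, with $x_s$ acting as $X_s$.

Put $h_s=1-\kappa_s^{-1}\alpha_sx_s$. Axiom (N1) gives
$$g_sx_s=h_sx_s=x_s,\qquad x_sg_s=-\kappa_sx_s,\qquad x_sh_s=-\kappa_s^{-1}x_s,\qquad h_s=g_s^{-1}.\tag{2.2}$$

## 3. The datum attached to a twist

Fix a twist and a ring homomorphism from the algebraic integers $\overline{\mathbb Z}$ to $k$. For $k=\mathbb C$, take the inclusion. Define $\chi$ on the basis of $\Gamma$ by

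* $\chi(d_s,d_s)=\kappa_s$;
* $\chi(d_s,d_t)=-e^{2\pi i/m_{st}}$ for distinct $s,t\in S_0$, with $1/\infty=0$;
* $\chi(d_s,d_t)=1$ for all other pairs of distinct blocks.

Set
$$R=k[\alpha_s:s\in S]\big/\big(\alpha_s\ (s\in S_0),\ \ (\kappa_s-1)\alpha_s^2\ (s\in S)\big).$$
Condition (2.1) holds on monomials, hence in general.

Put $a_{ss}=1+\kappa_s$. For $s\neq t$, put $a_{st}=-2\cos(\pi/m_{st})$ if $s,t$ share a block, and $a_{st}=0$ otherwise. Define an automorphism $\sigma_s$ of $R$ by
$$\sigma_s\alpha_s=-\alpha_s,\qquad \sigma_s\alpha_t=\alpha_t-a_{st}\alpha_s\quad(t\ne s).$$

There is a $\sigma_s$-derivation of $R$ sending each $\alpha_t$ to $a_{st}$. For $s\in S_0$ it is zero. For $s\notin S_0$ it is $(1-\sigma_s)/\alpha_s$ if $\kappa_s=1$, and $1+\kappa_s$ times the coefficient of $\alpha_s$ if $\kappa_s\neq1$. We may therefore form the free skew polynomial ring $\tilde A$, which has the words in the $x_s$ as a left $R$-basis and satisfies
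$$x_s\alpha_t=\sigma_s(\alpha_t)x_s+a_{st}.\tag{3.1}$$

For $m_{st}<\infty$, put $\eta_{st}=-1$ if $s,t$ lie in different blocks, are not both in $S_0$, and $4\mid m_{st}$. Otherwise put $\eta_{st}=1$. Let $K\subset k\langle x_s:s\in S\rangle$ be the ideal generated by the $x_s^2$ and by
$$\rho_{st}=\underbrace{x_sx_t\cdots}_{m_{st}}-\eta_{st}\underbrace{x_tx_s\cdots}_{m_{st}} .$$

**Theorem 3.1.** *The algebra $A=\tilde A/(K)$ is a nil-Hecke datum.*

When $S_0=S$, we have $R=k$, and $A$ is the ordinary nil-Coxeter algebra.

*Proof.* Axiom (N1) is immediate.

**Step 1: the $x_w$ form a basis of $k\langle x_s\rangle/K$.** They span by Tits' solution of the word problem.

Call a conjugate of $\langle s,t\rangle$ *negative* if $\eta_{st}=-1$. This is well defined, because $\eta_{st}$ depends only on the order of the subgroup and the conjugacy classes of its reflections. Choose distinct reflections $r_P,r'_P$ in each negative subgroup $P$.

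Two distinct reflections lie in at most one parabolic subgroup of rank two, since their roots determine its root plane. A reduced word $s_1\cdots s_n$ has the inversion sequence $(s_1\cdots s_i\cdots s_1)_{i}$. Give the word the sign $(-1)^N$, where $N$ is the finite number of $P$ for which both chosen reflections occur, with $r_P$ first.

A braid move reverses a segment of this sequence consisting of all reflections of one conjugate of $\langle s,t\rangle$. It therefore multiplies the sign by $\eta_{st}$. So the functional that sends reduced words for $w$ to their signs, and all other words to zero, kills $K$. This proves independence.

**Step 2: $A\boxtimes A$ is an $\tilde A$-module.** Let $r=\alpha_t$ with $t\notin S_0$, and put $c=\chi(x_s,r)$. Then
$$\sigma_s(r)=c^{-1}r-a_{st}\alpha_s,\qquad c\,g_sr=\sigma_s(r)g_s .$$
For $t\ne s$ we have $c=1$, and these follow from the definitions and (3.1). For $t=s$, use $c=\kappa_s^{-1}$ and $\kappa_s\alpha_s^2=\alpha_s^2$. Consequently
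$$X_s(r\otimes1)=(\sigma_s(r)\otimes1)X_s+a_{st},$$
and, modulo $J$,
$$X_s(1\otimes r)\equiv(c^{-1}rx_s+a_{st}g_s)\otimes1+\sigma_s(r)g_s\otimes x_s=X_s(r\otimes1).$$
So $X_s$ preserves $J$ and satisfies (3.1).

**Step 3: the relations.** For each generator $\rho$ of $K$ we prove

* (i) $\rho R\subset RK$ in $\tilde A$;
* (ii) $\rho(X)\in J$ in $A\otimes_kA$.

By (i), $RK$ is a two-sided ideal, so Step 1 gives (N2). Statement (ii) and Step 2 give (N3).

By (3.1), $x_s^2$ commutes with $R$. Also $X_s^2=(x_sg_s+\kappa_sg_sx_s)\otimes x_s=0$. From now on we work modulo the squares. We use the quantum binomial theorem in the following form:
$$UP=\zeta PU\ \text{ and }\ \Phi_n(\zeta)=0\quad\Longrightarrow\quad(P+U)^n=P^n+U^n.\tag{3.2}$$

*Case 1: $s,t$ lie in one block $C$.* Here $\chi(d_s,-)=1$, and the situation is classical. Let $R'=\overline{\mathbb Z}[\alpha_u:u\in C]$, with fraction field $Q$ and the geometric action of $W_C$. In $Q\rtimes W_C$, the elements $x_u=\alpha_u^{-1}(1-u)$ satisfy (3.1), square to zero and satisfy the braid relations ([KK]; see [Hi, Ch. IV] for arbitrary finite dihedral groups).

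Their products $x_w$ are left linearly independent, by Bruhat triangularity. This gives (i) over $R'$. Put $A'=\bigoplus R'x_w$. Then $A'\boxtimes A'$ embeds in $(Q\rtimes W_C)\otimes_Q(Q\rtimes W_C)$, where $X_u$ acts as $\alpha_u^{-1}(1-u\otimes u)$. This is the diagonal action of $Q\rtimes W_C$, which gives (ii).

Now specialize to $k$. The roots of other blocks commute with $x_s$ and $x_t$.

In the two remaining cases $m_{st}=2n$. Write $x=x_s$ and $y=x_t$.

*Case 2: different blocks, and $s,t$ are not both in $S_0$.* Put $z=xy-yx$. Then
$$z^n=(xy)^n+(-1)^n(yx)^n=\rho_{st}.$$
Every $\alpha_u$ commutes with at least one of $x,y$, and (3.1) gives $zr=\sigma_s\sigma_t(r)z$. This proves (i).

The element $z$ anticommutes with $x,y,\alpha_s,\alpha_t$. It therefore commutes with $G=g_tg_s$. Since $\chi(d_s,d_t)=1$, expanding $Z=X_sX_t-X_tX_s$ gives
$$
\begin{aligned}
Z&=z\otimes1-\alpha_sz\otimes x-\alpha_tz\otimes y+\alpha_s\alpha_tz\otimes xy+G\otimes z\\
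&\equiv z\otimes h_sh_t+G\otimes z\pmod J .
\end{aligned}
$$
Note that $h_sh_t=G^{-1}$. The elements $P=z\otimes G^{-1}$ and $U=G\otimes z$ satisfy
$$UP=\chi(z,z)PU=\kappa_s\kappa_t\,PU .$$
Since $ZJ\subset J$ and $J$ is a right ideal, $Z^n\equiv(P+U)^n$. Hence
$$Z^n\equiv z^n\otimes G^{-n}+G^n\otimes z^n=0 .$$
For $n>1$ this uses (3.2) and the definition of a twist. For $n=1$ no condition is needed.

*Case 3: $s,t\in S_0$.* Both $x$ and $y$ commute with $R$, so (i) holds. Also $g_s=g_t=1$. Put $\lambda=\chi(d_s,d_t)=-e^{\pi i/n}$ and $z=xy-\lambda yx$. As $(-\lambda)^n=-1$, we have $z^n=\rho_{st}$. Moreover,
$$X_sX_t-\lambda X_tX_s=P+V+U,$$
where $P=z\otimes1$, $\;V=(1-\lambda^2)\,x\otimes y$ and $U=1\otimes z$.

From $xz=-\lambda zx$ and $zy=-\lambda yz$ we obtain
$$VP=\lambda^2PV,\qquad UP=\lambda^2PU,\qquad UV=\lambda^2VU .$$
Since $\Phi_n(\lambda^2)=0$, two applications of (3.2) give
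$$\rho_{st}(X)=z^n\otimes1+V^n+1\otimes z^n.$$
This vanishes, because $V^2=0$, and $V=0$ when $n=1$. ∎

## 4. The category of comodules

Fix any nil-Hecke datum.

### The coproduct

Put $\Delta(a)=a\cdot(1\boxtimes1)=\sum a_1\boxtimes a_2$. For $A$-modules $E,F$ we have
$$E\boxtimes F=(A\boxtimes A)\otimes_{A\otimes_kA}(E\otimes_kF).$$
So (N3) makes $E\boxtimes F$ an $A$-module, with
$$a(e\boxtimes f)=\sum\chi(a_2,e)\,a_1e\boxtimes a_2f.\tag{4.1}$$
In particular, $\Delta(ab)=\sum\chi(a_2,b_1)\,a_1b_1\boxtimes a_2b_2$.

The element $g_s$ acts as $g_s\otimes g_s$. On a triple product with either bracketing, $x_s$ therefore acts as
$$x_s\otimes1\otimes1+g_s\otimes x_s\otimes1+g_s\otimes g_s\otimes x_s.$$
Hence $\Delta$ is coassociative.

Let $\varepsilon:A\to R$ take the coefficient of $x_e=1$. It identifies $R$ with the $A$-module $A/\sum_sAx_s$. The isomorphisms $R\boxtimes A\cong A\cong A\boxtimes R$ are $A$-linear, so (4.1) gives
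$$ar=\sum\chi(a_2,r)\,\varepsilon(a_1r)a_2,\qquad ar\boxtimes1=\sum a_1\boxtimes\varepsilon(a_2r).\tag{4.2}$$
Taking $r=1$ shows that $\varepsilon$ is a counit.

### Tensor products

A *comodule* is a graded left $R$-module $M$ with a coassociative, counital, $R$-linear map of degree zero
$$\delta:M\to A\boxtimes M,\qquad \delta(m)=\sum m_{-1}\boxtimes m_0=\sum_wx_w\boxtimes\xi^wm .$$
The operators $\xi^w$ satisfy $\xi^w(rm)=\chi(r,x_w)\,r\,\xi^wm$.

Define $mr=\sum\chi(m_0,r)\,\varepsilon(m_{-1}r)m_0$. Coassociativity and the two identities (4.2) give
$$\delta(mr)=\sum\chi(m_0,r)\,m_{-1}r\boxtimes m_0=\sum m_{-1}\boxtimes m_0r.\tag{4.3}$$
Thus $M$ is an $R$-bimodule. On the comodule $A$, this right action is right multiplication.

Using this right action, put $MN=M\otimes_RN$ and
$$\delta(m\otimes n)=\sum\chi(m_0,n_{-1})\,m_{-1}n_{-1}\boxtimes(m_0\otimes n_0).\tag{4.4}$$
The second equality in (4.3) makes this independent of the expression for $\delta(n)$. The first makes it $R$-balanced. It is counital, and both iterated coactions equal
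$$\sum\chi(m_{-1},n_{-2})\chi(m_0,n_{-2})\chi(m_0,n_{-1})\;m_{-2}n_{-2}\boxtimes m_{-1}n_{-1}\boxtimes(m_0\otimes n_0).$$
The usual associator respects (4.4). So comodules and their degree-zero maps form a monoidal category with unit $R$. Multiplication $A\otimes_RA\to A$ is a morphism.

The space $\operatorname{Hom}^\bullet(M,N)$ is spanned by the homogeneous left $R$-linear maps commuting with all $\xi^w$. If $\phi$ is such a map, then by (4.4) so are
$$(1\otimes\phi)(n\otimes m)=n\otimes\phi(m),\qquad(\phi\otimes1)(m\otimes n)=\chi(\phi,n)^{-1}\phi(m)\otimes n .$$
These satisfy the interchange law up to nonzero scalars. They also show that shifts commute with tensor products up to isomorphism. The ring $R=\operatorname{End}^\bullet(R)$ acts on Hom spaces by $r\phi=(r\otimes1)\circ\phi$.

### The generators

Let $B_s=R+Rx_s\subset A$. This is a subcomodule and a subalgebra. For a word $\mathbf w=(s_1,\dots,s_n)$, put
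$$B(\mathbf w)=B_{s_1}\cdots B_{s_n},\qquad \tau_{\mathbf w}=x_{s_1}\otimes\dots\otimes x_{s_n}.$$

**Definition.** $\mathcal S$ is the category of direct summands of finite direct sums of the comodules $B(\mathbf w)\langle\gamma\rangle$.

Its objects are free left $R$-modules of finite rank. Its morphism spaces are finite-dimensional and its idempotents split, so it is Krull–Schmidt.

Drop the index $s$ from $x_s,g_s,h_s,\kappa_s$. We have
$$\Delta x=x\boxtimes1+g\boxtimes x=1\boxtimes x+x\boxtimes h,\qquad\Delta h=h\boxtimes h.$$
Hence, on $MB_s$,
$$
\begin{aligned}
\xi^w(m\otimes1)&=\xi^wm\otimes1,\\
\xi^w(m\otimes x)&=\xi^wm\otimes x+c_{w,s}\,\chi(\xi^{ws}m,x)\,\xi^{ws}m\otimes h .
\end{aligned}\tag{4.5}
$$
Here $c_{w,s}=0$ if $ws>w$. If $ws<w$, then $c_{w,s}\in k^\times$ is defined by $x_{ws}x_s=c_{w,s}x_w$.

By induction, if $\mathbf w$ is a reduced word for $w$, then
$$\xi^yB(\mathbf w)=0\ \text{ for }y\not\le w,\qquad\xi^w\tau_{\mathbf w}\doteq h_{s_1}\otimes\dots\otimes h_{s_n}.\tag{4.6}$$

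Put $\Omega=x\otimes1-h\otimes x\in B_sB_s$. Equations (2.2) and (4.4) give
$$\delta\Omega=1\boxtimes\Omega,\qquad\delta(x\otimes x)=\kappa\,x\boxtimes\Omega+g\boxtimes(x\otimes x).$$
We therefore have the following comodule maps:

* $\mathrm{cup}:R\to B_sB_s$, with $1\mapsto\Omega$, of degree $d_s$;
* $\mathrm{split}:B_s\to B_sB_s$, with $1\mapsto\kappa\Omega$ and $x\mapsto x\otimes x$, of degree $d_s$;
* $\pi:B_s\to R$, with $h\mapsto0$ and $x\mapsto1$, of degree $-d_s$;
* $\mathrm{cap}:B_sB_s\to R$, with $b\otimes b'\mapsto\pi(bb')$, of degree $-d_s$.

**Lemma 4.1.** *The map $\Psi(\psi)=(1\otimes\mathrm{cap})(\psi\otimes1)$ is a bijection*
$$\operatorname{Hom}^\bullet(M,NB_s)\to\operatorname{Hom}^\bullet(MB_s,N)$$
*of degree $-d_s$. It satisfies $\Psi((\phi\otimes1)\psi)\doteq\phi\,\Psi(\psi)$. In particular, it takes homogeneous $R$-bases to $R$-bases.*

*Proof.* We have
$$
\begin{aligned}
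(\mathrm{cap}\otimes1)(1\otimes\mathrm{cup})(b)&=\pi(bx)-\kappa\,\pi(bh)x=b,\\
(1\otimes\mathrm{cap})(\mathrm{cup}\otimes1)(b)&=\chi(x,b)^{-1}\big(x\pi(b)-h\pi(xb)\big)=\kappa^{-1}b .
\end{aligned}
$$
Check the first identity on $b=1,x$ and the second on $b=h,x$, using (2.2). The usual adjunction argument now applies, up to nonzero scalars in each degree. ∎

**Lemma 4.2.** *If $\mathbf w,\mathbf w'$ are reduced words for the same element, there is a morphism $B(\mathbf w)\to B(\mathbf w')$ sending $\tau_{\mathbf w}$ to $\tau_{\mathbf w'}$.*

*Proof.* By Matsumoto's theorem, it suffices to treat the longest element $w_0$ of a finite dihedral subgroup $W_I$, where $I\subset S$. The span $A_I=\bigoplus_{u\in W_I}Rx_u$ is a subalgebra and a subcomodule. We claim that the elements $y_u=\xi^ux_{w_0}$, for $u\in W_I$, form a basis of it.

Let $s\in I$ and $us>u$. Apply $\xi^{us}$ to $x_{w_0}x_s=0$. By (4.5), $y_uh_s\doteq y_{us}x_s$. Multiplying on the right by $g_s$ gives $y_u\doteq y_{us}x_s$. Hence
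$$y_u\doteq y_{w_0}\,x_{w_0^{-1}u}.$$
Since $y_e=x_{w_0}$, it follows that $\varepsilon(y_{w_0})\in k^\times$. So $y_u$ is a nonzero scalar multiple of $x_{w_0^{-1}u}$ plus longer terms. This proves the claim.

Define an $R$-linear map $A_I\to B(\mathbf w')$ by $y_u\mapsto\xi^u\tau_{\mathbf w'}$. In every comodule, coassociativity says
$$\delta(\xi^um)=\sum_v(\xi^ux_v)\boxtimes\xi^vm.$$
Applying this to $m=x_{w_0}$ and $m=\tau_{\mathbf w'}$ shows that our map is a morphism. It sends $x_{w_0}$ to $\tau_{\mathbf w'}$. Compose it with multiplication $B(\mathbf w)\to A_I$ and rescale. ∎

## 5. The categorification theorem

**Theorem 5.1.** *Statements 1–3 of Theorem A hold for every nil-Hecke datum.*

### Leaves

**Proposition 5.2.** *For $M=B(s_1,\dots,s_n)$, there are reduced words $\mathbf w_i$, representing elements $w_i$, and homogeneous comodule maps $\phi_i:B(\mathbf w_i)\to M$ with the following properties. Put $b_i=\phi_i(\tau_{\mathbf w_i})$.*

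* *(L1) The $b_i$ form a left $R$-basis of $M$.*
* *(L2) For each $w$, the elements $\xi^wb_i$ with $w_i=w$ are $R$-linearly independent.*
* *(L3) $\sum_iq^{|\phi_i|}T_{w_i}=(1+T_{s_1})\cdots(1+T_{s_n})$.*

We call $\phi_i$ a *leaf*, with *label* $w_i$, *vector* $b_i$ and *leading coefficient* $b_i^\circ=\xi^{w_i}b_i$.

*Proof.* For $M=R$, take the identity. Given a leaf $\phi$ of $M$ with label $w$ and vector $b$, we define two leaves of $MB_s$, called its children. They have labels $w$ and $ws$, and both factor through $\phi\otimes1$.

If $ws>w$, take $\phi\otimes1$ and its restriction along $R\subset B_s$. Both have degree $|\phi|$. Up to scalars, their vectors are $b\otimes x$, with label $ws$, and $b\otimes1$, with label $w$.

If $y=ws<w$, use Lemma 4.2 to replace the source of $\phi$ by $B(\mathbf y)B_s$ without changing $b$. Take the children
$$(\phi\otimes1)(1\otimes\mathrm{split})\quad\text{and}\quad(\phi\otimes1)(1\otimes\mathrm{cup}).$$
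Both have degree $|\phi|+d_s$. The first has label $w$ and vector $\doteq b\otimes x$. The second has label $y$. It sends $v\in B(\mathbf y)$ to
$$\phi(v\otimes x)\otimes1-\chi(\phi,x)^{-1}\phi(v\otimes h)\otimes x .$$
So its vector lies in $b\otimes1+M\otimes x$. Its leading coefficient is its value at $v=\xi^y\tau_{\mathbf y}$, and for this $v$ we have $\phi(v\otimes h)\doteq b^\circ$ by (4.6).

The description of the vectors proves (L1). Property (L3) follows because $T_w(1+T_s)$ equals $T_w+T_{ws}$ if $ws>w$, and $q^{d_s}(T_w+T_{ws})$ otherwise.

For (L2), fix $y<ys$. By (4.5) and the computation above, the leading coefficients of the children are as follows, up to nonzero scalars.

| | child labelled $y$ | child labelled $ys$ |
|---|---|---|
| parent labelled $y$ | $b^\circ\otimes1$ | $b^\circ\otimes h$ |
| parent labelled $ys$ | in $b^\circ\otimes x+M\otimes1$ | in $b^\circ\otimes x+M\otimes h$ |

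Both $\{1,x\}$ and $\{h,x\}$ are left bases of $B_s$. So (L2) for $M$ gives independence in each column. ∎

### Characters

For a lower set $Y$ in the Bruhat order, put
$$M_Y=\{m\in M:\xi^wm=0\text{ for all }w\notin Y\}.$$
This is an additive functor of $M$.

For $M$ as in Proposition 5.2, $M_Y$ is spanned by the $b_i$ with $w_i\in Y$. These vectors lie in $M_Y$ by (4.6). Conversely, if $w$ is maximal among the labels occurring in $m=\sum r_ib_i$, then $\xi^wm\ne0$ by (4.6) and (L2).

It follows that $M_{\le w}/M_{<w}$ is projective, hence free, for every $M\in\mathcal S$. Define the $\mathbb Z[\Gamma]$-linear map
$$\operatorname{ch}M=\sum_wq^{-d(w)}\operatorname{rk}(M_{\le w}/M_{<w})\,T_w.$$
By (L3),
$$\operatorname{ch}B(s_1,\dots,s_n)=(1+T_{s_1})\cdots(1+T_{s_n}).\tag{5.1}$$

Evaluation at $1$ identifies $\operatorname{Hom}^\bullet(R,M)$ with $M_{\{e\}}$. Therefore
$$\text{the leaves labelled }e\text{ form an }R\text{-basis of }\operatorname{Hom}^\bullet(R,B(\mathbf w)).\tag{5.2}$$

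### Proof of Theorem 5.1

*Statement 2.* Let $M=B(\mathbf w)$, where $\mathbf w$ has length $n$. Let $N$ be the object of the reversed word. Let $\mathcal I\subset\operatorname{End}^\bullet(M)$ be the ideal spanned by maps that factor through objects of shorter words.

By (5.2) and Lemma 4.1, the leaves of $MN$ labelled $e$ give an $R$-basis of $\operatorname{End}^\bullet(M)$. Each descends from a leaf $\phi_i$ of $M$, and the corresponding endomorphism factors through $\phi_i$. It therefore lies in $\mathcal I$ unless $w_i$ has length $n$.

A label of length $n$ occurs only if $\mathbf w$ is reduced, and then only for one leaf. This leaf has exactly one descendant labelled $e$, since each of the remaining $n$ steps must shorten the label. The corresponding endomorphism has degree zero.

So the degree-zero part of $\operatorname{End}^\bullet(M)/\mathcal I$ has dimension at most one, and it is zero if $\mathbf w$ is not reduced. An indecomposable summand whose idempotent lies in $\mathcal I$ is, by Krull–Schmidt, a summand of a shifted object of a shorter word. Thus $M$ has at most one indecomposable summand that does not come from shorter words, and none if $\mathbf w$ is not reduced.

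Suppose $\mathbf w$ is reduced and represents $w$. Then $M/M_{<w}$ has rank one. So exactly one indecomposable summand $B_{\mathbf w}$ has $\xi^w\ne0$. This summand does not come from a shorter word, because $\xi^w$ vanishes on those objects.

Let $\mathbf w'$ be another reduced word for $w$. The morphisms of Lemma 4.2 induce isomorphisms on the rank-one quotients. The resulting composite $B_{\mathbf w}\to B_{\mathbf w'}\to B_{\mathbf w}$ is therefore not nilpotent, so it is invertible. Hence $B_w:=B_{\mathbf w}$ depends only on $w$.

By induction on $n$, every indecomposable is some $B_w\langle\gamma\rangle$. By construction, $\operatorname{ch}B_w\in T_w+\sum_{y<w}\mathbb N[\Gamma]T_y$. So these objects are pairwise non-isomorphic.

*Statement 1.* By triangularity, $\operatorname{ch}$ takes the basis $[B_w]$ to a basis of $H$. By induction on length, the classes $[B(\mathbf w)]$ span $K_0(\mathcal S)$ over $\mathbb Z[\Gamma]$. Equation (5.1) then shows that $\operatorname{ch}$ is multiplicative.

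*Statement 3.* For objects of words, this follows from Lemma 4.1, (5.2), (L3) and the identity $\omega(1+T_s)=q^{-d_s}(1+T_s)$. Freeness passes to direct summands. Both sides of the rank formula are biadditive and transform alike under shifts, so the formula holds on all of $K_0(\mathcal S)$. ∎

## 6. Self-duality

We prove statement 4 for the datum of §3. Let the bar on $k$ be complex conjugation in the first case of that statement, and the identity in the second. Then $\bar\chi=\chi^{-1}$. Extend the bar to $R$ by $\bar\alpha_s=\kappa_s^{-3}\alpha_s$. For a reduced word $s_1\cdots s_n$ for $w$, put
$$\theta_w=\prod_{i<j}\chi(d_{s_i},d_{s_j})^{-1}.$$
This depends only on $w$.

Consider finitely generated graded $R$-modules with operators $\xi^w$ of degree $-d(w)$ satisfying $\xi^w(rm)=\chi(r,x_w)r\xi^wm$. They form a category containing $\mathcal S$ as a full subcategory closed under summands.

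For such a module $M$, let $DM$ consist of the additive maps $f:M\to R$ with $f(rm)=\chi(r,m)^{-1}\bar rf(m)$. Set
$$(rf)(m)=\chi(r,m)^{-1}rf(m),\qquad(\xi^wf)(m)=\theta_wf(\xi^wm).$$
This defines an additive contravariant endofunctor that preserves ungraded ranks of free modules. Composing with the automorphism $r\mapsto\chi(r,\gamma)^{-1}r$ gives $(DM)\langle-\gamma\rangle\cong D(M\langle\gamma\rangle)$.

**Lemma 6.1.** *If $M\in\mathcal S$ and $DM\cong M\langle-\gamma\rangle$, then $D(MB_s)\cong(MB_s)\langle-\gamma-d_s\rangle$.*

*Proof.* Write the given isomorphism as a pairing on $M$. It is linear in the first variable and bar-linear in the second, in the twisted sense above, and
$$\langle\xi^wm',m\rangle=\theta_w\langle m',\xi^wm\rangle.\tag{6.1}$$
Put $\alpha=\alpha_s$, $\kappa=\kappa_s$ and $\nu(m',m)=\chi(m',\alpha)\chi(m,\alpha)$. The definition of the right action gives
$$m\alpha=\chi(m,\alpha)\Big(\alpha m+\sum_t\kappa a_{ts}\,\xi^tm\Big).$$
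The bar multiplies $\alpha$ and every $\kappa a_{ts}$ by $\kappa^{-3}$. Hence
$$\langle m'\alpha,m\rangle=\kappa^3\nu(m',m)\,\langle m',m\alpha\rangle.\tag{6.2}$$

Define a pairing on $MB_s$ by
$$
\begin{aligned}
\langle m'\otimes1,m\otimes1\rangle&=\kappa^{-1}\langle m'\alpha,m\rangle,&\quad
\langle m'\otimes1,m\otimes x\rangle&=\nu(m',m)\langle m',m\rangle,\\
\langle m'\otimes x,m\otimes1\rangle&=\langle m',m\rangle,&
\langle m'\otimes x,m\otimes x\rangle&=0 .
\end{aligned}
$$
It has the required degree and twisted linearity. It is perfect because its matrix is block triangular with invertible antidiagonal blocks. Since $m\otimes h=m\otimes1-\kappa^{-1}m\alpha\otimes x$, the definition and (6.2) give
$$\langle m'\otimes h,m\otimes1\rangle=0=\langle m'\otimes1,m\otimes h\rangle.$$

We check (6.1) using (4.5). For the pair $(m'\otimes1,m\otimes1)$, use $\xi^w(m'\alpha)=(\xi^wm')\alpha$, which is (4.3). For the two mixed pairs, use the last display.

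For the pair $(m'\otimes x,m\otimes x)$, both sides vanish if $ws>w$. If $y=ws<w$, both sides equal
$$c_{w,s}\,\chi(m,x)^{-1}\theta_y\langle m',\xi^ym\rangle,$$
because $c_{w,s}=\pm1$ and $\theta_w\chi(d(y),d_s)=\theta_y$. ∎

Start from the pairing $\langle r,r'\rangle=r\bar r'$ on $R$. The lemma gives
$$DB(s_1,\dots,s_n)\cong B(s_1,\dots,s_n)\Big\langle-\sum_i d_{s_i}\Big\rangle.$$
So $D$ preserves $\mathcal S$. By (5.1), it induces the bar involution on $H$.

Counting the indecomposable summands of $B(\mathbf w)$ shows that $D$ takes each of them to an indecomposable object. For reduced $\mathbf w$, the summand $B_w$ is the only one with $\xi^w\neq0$, and $D$ preserves this property. Thus $DB_w\cong B_w\langle-d(w)\rangle$. This completes the proof of Theorem A. ∎

## 7. Soergel's bimodules as a special case

Let $V$ be a reflection faithful representation as in [So]. Take $\Gamma=\mathbb Z$, $d_s=-2$, $\chi=1$ and $R=\operatorname{Sym}V^*$, with fraction field $Q$. Let $A\subset Q\rtimes W$ be generated by $R$ and the elements $x_s=\alpha_s^{-1}(1-s)$.

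These elements satisfy the braid relations up to nonzero scalars. For $m_{st}=2$ they commute. For $2<m_{st}<\infty$, faithfulness forces the eigenvalues of $st$ on the span of $\alpha_s,\alpha_t$ to be roots of $\Phi_{m_{st}}$. The two reflections therefore lift to a dihedral pair in characteristic zero, where the classical relation holds after rescaling a root. This rescaling does not affect the relation when $m_{st}$ is even, and it is by a unit when $m_{st}$ is odd. As in Case 1 of §3, $A$ is then a nil-Hecke datum.

The map $f\otimes f'\mapsto fx_sf'$ identifies $R\otimes_{R^s}R$ with $B_s$, up to shift. For $M\in\mathcal S$, the localization $Q\otimes_RM$ is a comodule over the group coalgebra $\bigoplus_wQw$. It is therefore $W$-graded, and $mr=w(r)m$ on the component of $w$.

Since $V$ is faithful, every bimodule map preserves this grading and so is a comodule map. Thus $\mathcal S$ is the category of Soergel bimodules. Theorem 5.1 specializes to Soergel's categorification theorem, classification and Hom formula.
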